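\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Proj}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\mir}{\operatorname{mir}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Arithmetic monodromy of toric hypersurfaces]
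{Arithmeticity of the monodromy of odd-dimensional toric hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the hypersurfaces $\sum_{a\in A}c_ax^a=t$ in a torus of even dimension $n\ge4$, where $A$ is any generating set of the character lattice whose convex hull contains the origin in its interior. We prove that their monodromy group has finite index in the integral symplectic group unless the convex hull is a simplex and $A$ has an explicit, very special form. As an application, exactly three of the four-dimensional reflexive polytopes give a Batyrev family of Calabi-Yau threefolds with thin monodromy.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The monodromy group of a family of algebraic varieties is called \emph{arithmetic} if it has finite index in the integer points of its Zariski closure, and \emph{thin} otherwise. Griffiths-Schmid \cite{GS} asked whether it is always arithmetic. It is not \cite{DM,Nori}, and telling the two cases apart remains a basic problem; see Sarnak \cite{Sarnak}. Both cases occur for hypersurfaces. The family of all smooth hypersurfaces of given degree in a projective space has arithmetic monodromy \cite{Beauville}, whereas the mirror quintic family has thin monodromy \cite{BT}. Each of these families is specified by a set of monomials, so one is led to ask: \emph{``Which sets of monomials give thin monodromy?''} We show that for hypersurfaces of odd dimension, when one of the monomials is interior, thinness is confined to an explicit class of simplices.

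Here is the setting. Let $M$ be a lattice of even rank $n\ge4$ and let $T=\Hom(M,\C^*)$. Let $A\subset M\setminus\{0\}$ be a finite set which generates $M$ and whose convex hull $P$ contains $0$ in its interior. Put
\[
W_c(x)=\sum_{a\in A}c_ax^a,\qquad Z_{c,t}=\{x\in T\;;\;W_c(x)=t\}.
\]
For generic $(c,t)$, the quotient $V_\Z$ of $H_{n-1}(Z_{c,t},\Z)$ by the radical of the intersection form is a symplectic lattice. Varying $(c,t)$ gives the monodromy group $\Gamma_A\subset\Sp(V_\Z)$.

Let $S$ be the vertex set of a lattice simplex with $0$ in its relative interior. Its \emph{weights} are the positive integers $w_a$ with $\sum_{a\in S}w_aa=0$ and $\gcd(w_a)=1$. For $F\subset S$ we write
\[
w_F=\sum_{a\in F}w_a,\qquad e_F=\frac1{w_F}\sum_{a\in F}w_aa .
\]
A \emph{tower} is a set $S\cup\{e_{F_1},\dots,e_{F_s}\}$, $s\ge0$, where
\begin{equation}\label{eq:tower}
F_1\subsetneq\dots\subsetneq F_s\subsetneq S,\qquad |F_j|\ge2,\qquad w_{F_j}\mid w_a\ \text{ for all }a\in S\setminus F_j .
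\end{equation}
The divisibility condition implies $e_{F_j}\in\Z S$. We can now state the main result.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro_main}
The group $\Gamma_A$ has finite index in $\Sp(V_\Z)$, unless $A$ is a tower whose least weight is attained at three or more vertices. In particular, $\Gamma_A$ is arithmetic whenever $P$ is not a simplex.
\end{theorem}

No smoothness or reflexivity is assumed, and $A$ may be arbitrarily sparse in $P$. An exception is necessary, since the mirror quintic is the tower with weights $(1,1,1,1,1)$. We do not decide all the excepted towers; for $s=0$ they give hypergeometric groups in one variable, for which the problem is open in general. For Batyrev's Calabi-Yau threefolds we obtain a complete answer.

\begin{theorem}[Theorem \ref{thm:CY}]\label{thm:intro_CY}
Let $P$ be a four-dimensional reflexive polytope. The monodromy of the Calabi-Yau hypersurfaces with Newton polytope $P$, acting on the polynomial part of $H^3$, is thin if and only if $P$ is the fan polytope of $\Proj^4$, of $\Proj^4/(\Z/5\Z)$ or of $\Proj(1,1,1,1,4)$.
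\end{theorem}

Thus thin monodromy occurs for three of the $473{,}800{,}776$ polytopes of Kreuzer-Skarke \cite{KS}.

The proof has two geometric sources of special pairs of vanishing cycles. The first is a collision of two critical values of $W_c$, and we classify the sets $A$ for which no collision is possible (Theorem \ref{thm:classification}). For those sets the $K$-group of the mirror toric orbifold supplies the pairs, through Iritani's identification of this group with the lattice of Lefschetz thimbles \cite{Iritani}. The same identification shows that $\Gamma_A$ is always Zariski dense.

Earlier results concern either complete linear systems or particular hypergeometric equations. Beauville \cite{Beauville} used Janssen's theory of vanishing lattices \cite{Janssen}, which needs two vanishing cycles with intersection number one; sparse families often have none. Curves in smooth toric surfaces were treated by Cr\'etois-Lang \cite{CL} and Salter \cite{Salter}. In one variable, the fourteen hypergeometric Calabi-Yau families were decided by Brav-Thomas \cite{BT}, Singh-Venkataramana \cite{SV} and Singh \cite{Singh}; see also \cite{FMS,BDN}. In several variables, Venkataramana \cite{Venky} proved arithmeticity for cyclic covers of the line with many branch points. Our group-theoretic input is the criterion of \cite{SV}, in the form used by Bajpai-Dona-Nitsche \cite{BDN}. Our analysis of collisions uses the Horn-Kapranov parametrization \cite{Kapranov}. Its behavior under grouping parallel vectors, its behavior under isogenies, and its cusps were studied in \cite{CC}, \cite{CD} and \cite{Forsgard} respectively.

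Section 2 sets up the monodromy group and the criterion for arithmeticity. Section 3 relates vanishing cycles to line bundles and proves Zariski density. Section 4 studies collisions and proves the main theorem. Section 5 deals with Calabi-Yau threefolds. Two lemmas are proved in the Appendix.

Throughout, $n$ is even and at least $4$, and $A$ is as above. We use Picard-Lefschetz theory as presented in \cite{AGV}.

\vspace{5pt}
\noindent{\bf Notation}
\vspace{5pt}

\begin{tabular}{ll}
$M$, $T$ & lattice of rank $n$ and its torus \\
$A$, $P$ & support of $W_c$ and its convex hull \\
$V_\Z$, $V$ & $H_{n-1}(Z_{c,t},\Z)$ modulo the radical, and $V_\Z\otimes\Q$ \\
$\pair{\cdot}{\cdot}$ & intersection form \\
$\tau_\delta$ & transvection $v\mapsto v+\pair{v}{\delta}\delta$ \\
$R$ & lattice $H_n(T,Z_{c,t};\Z)$ of Lefschetz thimbles.
\end{tabular}

\section{Monodromy group of toric hypersurfaces}

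This section collects the facts on vanishing cycles and on transvections that the proof requires.

\subsection{Definition}
Let $\cN\subset\C^A$ be the set of $c$ such that, for every proper face of $P$, the part of $W_c$ supported on that face has no critical point in $T$. This set is Zariski open and dense \cite{Kouchnirenko}. Let $U\subset\cN\times\C$ be the set of $(c,t)$ such that $t$ is a regular value of $W_c$.

Choose a smooth projective toric compactification of $T$ refining the normal fan of $P$. For $c\in\cN$ and every $t$, the closure $\overline Z_{c,t}$ is transverse to the boundary strata \cite{DK}. Hence the $Z_{c,t}$ form a fiber bundle over $U$, and $W_c$ is locally trivial at infinity. We define $\Gamma_A$ to be the image of $\pi_1(U)$ in $\Sp(V_\Z)$.

When all $c_a$ are positive, $W_c$ is proper and strictly convex in logarithmic co-ordinates on $T_{>0}=\Hom(M,\R_{>0})$. Its minimum there is a non-degenerate critical point, the \emph{conifold point} \cite{Galkin}. This holds on a torus of any dimension, as long as the Newton polytope has $0$ in its interior.

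\begin{lemma}\label{lem:generic}
There is a dense Zariski open subset $\cN'\subset\cN$ over which $W_c$ is a Morse function with distinct critical values. The group $\pi_1(\cN')$ acts transitively on the critical points.
\end{lemma}
\begin{proof}
The variety $\{(c,x)\;;\;dW_c(x)=0\}$ is a vector bundle of rank $|A|-n$ over $T$. So it is smooth and irreducible of dimension $|A|$. Its projection to $\C^A$ is \'etale exactly at the non-degenerate critical points, and such points exist. Therefore the projection is a connected covering over a dense Zariski open set.

If $u(c)$ is the value at a non-degenerate critical point $x(c)$, then
\begin{equation}\label{eq:du}
\partial u/\partial c_a=x(c)^a .
\end{equation}
Since $A$ generates $M$, distinct critical points give distinct functions $u$.
\end{proof}

\subsection{Vanishing cycles}
For $c\in\cN'$, a distinguished system of paths from $t$ to the critical values gives a basis of thimbles $\Delta_1,\dots,\Delta_N$ of $R=H_n(T,Z_{c,t};\Z)$. Put $\delta_i=\partial\Delta_i$. By a \emph{vanishing cycle} we mean the class in $V_\Z$ of a parallel translate, within $U$, of such a boundary. The set of vanishing cycles is $\Gamma_A$-invariant. By the Picard-Lefschetz formula, $\tau_\delta\in\Gamma_A$ for every vanishing cycle $\delta$.

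\begin{remark}\label{rem:local}
Let $c^0\in\C^A$ be arbitrary, not necessarily in $\cN$, and let $p$ be an isolated critical point of $W_{c^0}$. For $c\in\cN'$ near $c^0$, the function $W_c$ is a Morsification of the germ at $p$. We may choose the local vanishing paths so that they avoid all other critical values of $W_c$. Thus a distinguished basis of the Milnor lattice at $p$ maps to vanishing cycles. So does its orbit under the local monodromy group, which is the set of all local vanishing cycles.
\end{remark}

Let $\Omega=(d\log x_1\wedge\dots\wedge d\log x_n)/dW_c$ be the residue form on $Z=Z_{c,t}$.

\begin{lemma}\label{lem:span}
The classes $\delta_1,\dots,\delta_N$ span $V$, and integration of $\Omega$ defines a linear function on $V$.
\end{lemma}
\begin{proof}
By Poincar\'e duality, $V^*$ is the image of $H_c^{n-1}(Z)\to H^{n-1}(Z)$, which is pure of weight $n-1$. An element of $V^*$ which kills $\partial R$ comes from $H^{n-1}(T)$. That group is pure of weight $2(n-1)$, so the element is zero. This proves the first assertion.

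Because $0$ is interior to $P$, the form $\Omega$ extends holomorphically to $\overline Z$ \cite{DK}. Its class lies in $F^{n-1}$, so it restricts to zero on $\overline Z\setminus Z$, which has dimension $n-2$. Hence it comes from $H^{n-1}_c(Z)$.
\end{proof}

\subsection{Transvections and arithmeticity}
A \emph{transvection along} $u\in V\setminus\{0\}$ is a map $v\mapsto v+\lambda\pair vu u$ with $\lambda\in\Q^*$.

\begin{theorem}[{Singh-Venkataramana \cite[Theorem 1.2]{SV}}]\label{thm:SV}
Let $\Gamma\subset\Sp(V_\Z)$ be Zariski dense in $\Sp(V)$. Suppose that $\Gamma$ contains three transvections whose directions span a three-dimensional, non-isotropic subspace $E$. Suppose also that the group generated by their restrictions to $E$ contains a non-trivial element of the unipotent radical of $\Sp(E)$. Then $\Gamma$ has finite index in $\Sp(V_\Z)$.
\end{theorem}

Part (i) of the next lemma appears in \cite{BDN}.

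\begin{lemma}\label{lem:criterion}
A Zariski dense subgroup $\Gamma\subset\Sp(V_\Z)$ has finite index if it contains one of the following:

(i) transvections along linearly independent vectors $u,v$ with $\pair uv=0$;

(ii) $\tau_\delta$ and $\tau_\epsilon$, where $|\pair\delta\epsilon|$ is $1$ or $2$;

(iii) $\tau_{\delta+k\epsilon}$ for all $k\in\Z$, where $|\pair\delta\epsilon|=3$.
\end{lemma}
\begin{proof}
(i) By density, some $w\in\Gamma u$ pairs non-trivially with both $u$ and $v$. The group $\Gamma$ contains a transvection along $w$. Rescale $u,v$ so that $\pair uw=\pair vw=1$. The span $E$ of $u,v,w$ is three-dimensional, with radical $\Q(u-v)$. For a suitable integer $k>0$, the maps $\tau_u^k$ and $\tau_v^k$ are powers of the given transvections. The element $\tau_u^k\tau_v^{-k}$ acts on $E$ by $y\mapsto y+k\pair yu(u-v)$. So Theorem \ref{thm:SV} applies.

(ii), (iii) The given transvections act trivially on the orthogonal complement of $E=\Q\delta+\Q\epsilon$. We claim that they generate a subgroup of finite index in $\SL(\Z\delta+\Z\epsilon)$. In case (ii) this subgroup is generated by $\mat1m01$ and $\mat10m1$ with $m=1$ or $2$, and the claim is classical. In case (iii) it is the normal closure of $\beta=\mat10{-3}1$ in $\Gamma_1(3)=\langle\alpha,\beta\rangle$, where $\alpha=\mat1101$. Its index there is at most $3$, because $(\alpha\beta)^3=1$.

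If $E=V$ we are done. Otherwise, by density, some $w\in\Gamma\delta$ has non-zero components $u\in E$ and $w-u\in E^\perp$. By the claim, $\Gamma$ contains a transvection along $u$. Now (i) applies to $u$ and $w$.
\end{proof}

\section{Vanishing cycles and line bundles on toric orbifolds}

The function $W_c$ is the Landau-Ginzburg mirror of a weak Fano toric orbifold. We use this to prove Zariski density and to compute intersection numbers.

\subsection{The $K$-group and Lefschetz thimbles}
Consider a projective simplicial stacky fan in $M$ whose ray vectors belong to $A$. We call its toric orbifold $\cX$ \emph{adapted to $A$} if $-K_\cX$ is nef and the convex hull of the ray vectors is $P$. A regular triangulation of $\partial P$ by its vertices gives an example.

Let $h$ be the monodromy of $R$ as $t$ goes once around a large circle.

\begin{theorem}[Iritani \cite{Iritani}]\label{thm:mirror}
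Let $\cX$ be adapted to $A$. For a suitable positive $c\in\cN$ and $t\gg0$, there is an isomorphism $\mir\colon K(\cX)\otimes\C\to R\otimes\C$ with the following properties.

(i) $\mir(\cO_\cX)$ is the class of $\{x\in T_{>0}\;;\;W_c(x)\le t\}$, suitably oriented.

(ii) Tensoring by a line bundle corresponds to the monodromy along a loop in $\cN$. Tensoring by $K_\cX$ corresponds to $h^{\pm1}$.

(iii) $\pair{\partial\mir(E)}{\partial\mir(F)}=\pm(\chi(E,F)-\chi(F,E))$.
\end{theorem}

This is the content of Propositions 2.10 and 4.8, Theorem 4.14 and Section 4.3.1 of \cite{Iritani}, with the remaining elements of $A$ taken as extra vectors. The positivity hypothesis there holds by \cite[Lemma 3.3]{Iritani}, and the mirror theorem assumed there was proved in \cite{CCIT}. What \cite{Iritani} identifies with $\chi$ is the pairing of thimbles running in opposite directions, that is, the Seifert form. For even $n$, its antisymmetrization is the intersection form of the boundaries up to sign. This gives (iii).

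\subsection{Zariski density}
The argument below is a global variant of the Gabrielov-Lazzeri proof that Dynkin diagrams of singularities are connected; see \cite{AGV}.

\begin{proposition}\label{prop:dense}
The group $\Gamma_A$ is Zariski dense in $\Sp(V)$.
\end{proposition}
\begin{proof}
Form the graph on $\Delta_1,\dots,\Delta_N$ with an edge whenever $\pair{\delta_i}{\delta_j}\ne0$. Its connected components give a decomposition $R=R_1\oplus\dots\oplus R_k$. Each summand is preserved by the Picard-Lefschetz transformations, hence by $h$.

An elementary change of distinguished paths only adds to a thimble a multiple of an adjacent one. So the decomposition, and the corresponding partition of the critical points, do not depend on the paths. By Lemma \ref{lem:generic}, $\pi_1(\cN')$ permutes the summands transitively. This action commutes with $h$. Consequently, if $\nu$ is the logarithm of the unipotent part of $h$, then $k$ divides the rank of $\nu^n$.

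Take $\cX$ adapted to $A$, and identify $K(\cX)\otimes\C$ with the cohomology of its inertia stack. By Theorem \ref{thm:mirror} (ii), $\nu$ becomes multiplication by $\pm c_1(\cX)$. We have $c_1(\cX)^n\ne0$ because $-K_\cX$ is nef and big, and all twisted sectors have dimension less than $n$. So $\nu^n$ has rank one, and $k=1$.

By Lemma \ref{lem:span}, a non-zero subspace of $V$ stable under all $\tau_{\delta_i}-1$ contains some $\delta_i$. Since the graph is connected, it contains all of them and equals $V$. A Lie subalgebra of $\mathfrak{sp}(V)$ which acts irreducibly and is generated by maps $v\mapsto\pair v\delta\delta$ is all of $\mathfrak{sp}(V)$, by the Kazhdan-Margulis lemma \cite[5.11]{Deligne}. The proposition follows.
\end{proof}

\begin{corollary}\label{cor:linebundle}
Suppose that an orbifold $\cX$ adapted to $A$ has a line bundle $\cL$ with $|\chi(\cL)-\chi(\cL^{-1})|\in\{1,2\}$. Then $\Gamma_A$ has finite index in $\Sp(V_\Z)$.
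\end{corollary}
\begin{proof}
The sphere $T_{>0}\cap Z_{c,t}$ shrinks to the conifold point as $t$ decreases, and it meets no other critical point on the way. So $\partial\mir(\cO_\cX)$ is a vanishing cycle. By Theorem \ref{thm:mirror} (ii), so is $\partial\mir(\cL)$. Now apply Theorem \ref{thm:mirror} (iii) and Lemma \ref{lem:criterion} (ii).
\end{proof}

\section{Collisions of critical values and arithmeticity}

We show that a collision forces arithmeticity, and then determine the sets which have no collision.

\subsection{Collisions}
A non-empty finite set $B\subset M\setminus\{0\}$ is \emph{balanced} if its elements satisfy a linear relation with all coefficients positive. Let $L_B\subset\Z^B$ be its lattice of relations. We call the rank of $L_B$ the \emph{corank} of $B$. Taking supports, the $j$-dimensional faces of the cone of non-negative relations correspond to the balanced subsets of corank $j$, for $j\ge1$.

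\begin{definition}
A balanced set $B$ \emph{has a collision} if some function $\sum_{a\in B}c_ax^a$, $c\in\C^B$, on the torus $T_B=\Hom(\Z B,\C^*)$ has either a degenerate isolated critical point, or two distinct isolated critical points with the same value.
\end{definition}

\begin{proposition}\label{prop:collision}
If $A$ has a collision, then $\Gamma_A$ has finite index in $\Sp(V_\Z)$.
\end{proposition}
\begin{proof}
A degenerate isolated critical point is adjacent to $A_2$, so it has two local vanishing cycles with intersection number $\pm1$. In this case we conclude by Remark \ref{rem:local}, Proposition \ref{prop:dense} and Lemma \ref{lem:criterion} (ii).

Otherwise some $W_{c^0}$ has non-degenerate critical points $p_1\ne p_2$ with common value $t^0$. Let $u_1(c),u_2(c)$ be the corresponding critical values for $c$ near $c^0$. For $(c,t)\in U$ near $(c^0,t^0)$ we obtain vanishing cycles $\delta,\delta'$ with disjoint supports, so $\pair\delta{\delta'}=0$. By the Morse lemma with parameters,
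\[
\int_{\delta}\Omega=(t-u_1(c))^{n/2-1}g_1(c,t),\qquad
\int_{\delta'}\Omega=(t-u_2(c))^{n/2-1}g_2(c,t),
\]
where $g_1,g_2$ are holomorphic and non-zero near $(c^0,t^0)$.

By Lemma \ref{lem:span}, $\delta$ and $\delta'$ are non-zero in $V$. If they were proportional, the two periods would have the same zero set. As $n\ge4$, this would give $u_1=u_2$, and then $p_1=p_2$ by (\ref{eq:du}). So they are independent, and Lemma \ref{lem:criterion} (i) applies.
\end{proof}

\subsection{The monodromy group is arithmetic}

\begin{theorem}\label{thm:main}
If $\Gamma_A$ has infinite index in $\Sp(V_\Z)$, then $A$ is a tower whose least weight is attained at three or more vertices.
\end{theorem}

For such a tower all vertices of least weight lie in $F_1$ when $s\ge1$, so $s\le n-2$. This gives some conditions which are easy to check.

\begin{corollary}
The group $\Gamma_A$ is arithmetic if $P$ is not a simplex, or if $A$ meets the interior of $P$, or if $|A|\ge2n$.
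\end{corollary}

The theorem rests on a classification in which one further configuration appears. A \emph{square pyramid} is a set $\{a,a',b,b'\}\sqcup C$ with $C\ne\emptyset$ whose lattice of relations has a basis
\begin{equation}\label{eq:square}
a+a'+\sum_{e\in C}\mu_ee=0,\qquad b+b'+\sum_{e\in C}\mu_ee=0,\qquad\mu_e\in\Z_{>0}.
\end{equation}
Up to scale, its only affine relation is $a+a'=b+b'$. So all its elements are vertices of its convex hull.

\begin{theorem}\label{thm:classification}
If $A$ has no collision, then the vertices of $P$ generate $M$. Moreover, either $A$ is a tower or the vertices of $P$ form a square pyramid.
\end{theorem}

\subsubsection{Proof of Theorem \ref{thm:main} from Theorem \ref{thm:classification}}
By Proposition \ref{prop:collision}, $A$ has no collision.

Suppose that the vertices of $P$ form a square pyramid. Let $\cX$ be the quotient of $(\C^2\setminus0)\times(\C^{2+|C|}\setminus0)$ by $(\C^*)^2$ acting with weights
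\[
(1,0),\ (1,0);\qquad(0,1),\ (0,1),\ (\mu_e,\mu_e)_{e\in C}.
\]
By (\ref{eq:square}), its ray vectors are the vertices of $P$. Its nef cone is spanned by $(1,0)$ and $(1,1)$, and $-K_\cX$ is a positive multiple of $(1,1)$. So $\cX$ is adapted to $A$. It is a bundle of weighted projective spaces over $\Proj^1$, and the pull-back $\cL$ of $\cO(1)$ has $\chi(\cL)=2$, $\chi(\cL^{-1})=0$. This contradicts Corollary \ref{cor:linebundle}.

Hence $A$ is a tower, and the weighted projective stack $\Proj((w_a)_{a\in S})$ is adapted to $A$. Let $w$ be the least weight. Then $\chi(\cO(-w))=0$, and $\chi(\cO(w))$ is the number of vertices of weight $w$. By Corollary \ref{cor:linebundle}, this number is at least three. \qed

\subsection{Sets without collision}
The following lemma reduces Theorem \ref{thm:classification} to small corank. It is proved in Appendix \ref{subsec:lifting}.

\begin{lemma}\label{lem:lifting}
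Let $B'\subset B$ be balanced sets. Then $B$ has a collision in each of the following cases:

(i) $B'$ has a collision;

(ii) $\Z B'$ is a proper sublattice of finite index in $\Z B$.
\end{lemma}

\subsubsection{Parametrization of critical points}\label{subsubsec:param}
Let $B$ be balanced and put $L=L_B$. Let $D_a\in L^\vee$ be the $a$-th co-ordinate and put $K=\sum_aD_a$. For $p\in(\C^*)^B$ define $q(p)\in\Hom(L,\C^*)$ by
\[
q(p)(\ell)=\prod_{a\in B}p_a^{\ell_a}.
\]
For $c\in(\C^*)^B$, the map $x\mapsto p=(c_ax^a)_a$ identifies $T_B$ with the fiber $q^{-1}(q(c))$. The critical scheme of $\sum c_ax^a$ becomes the intersection of this fiber with $L\otimes\C$, and the critical value at $p$ is $K(p)$.

For $\kappa\ne0$ put
\[
H_\kappa=\{p\in L\otimes\C\;;\;K(p)=\kappa,\ p_a\ne0\text{ for all }a\}.
\]
A function is locally constant on its critical set. So if $q|_{H_\kappa}$ has finite fibers, the points of $H_\kappa$ correspond to isolated critical points. We obtain the following test:
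\begin{equation}\label{eq:test}
\begin{minipage}{0.85\textwidth}
\emph{If $q|_{H_\kappa}$ has finite fibers and is not an injective immersion, then $B$ has a collision.}
\end{minipage}
\end{equation}

\subsubsection{Corank two}

\begin{lemma}\label{lem:corank2}
A balanced set $B$ of corank two without collision is a square pyramid or a tower with $s=1$.
\end{lemma}
\begin{proof}
The vectors $D_a$ span $L^\vee\otimes\R$ and lie in an open half-plane. Let $C$ be the set of $a$ for which $D_a$ is proportional to $K$. Group the other $D_a$ by the rays they span, and let $v_1,\dots,v_k$ be the sums over the groups. Then $\sum_jv_j=\lambda K$ with $\lambda>0$, and therefore $k\ge2$.

Parametrize the line $K=1$ affinely by $p(z)$. Then $v_j(p(z))=m_j(z-z_j)$, with $m_j\ne0$ and distinct $z_j$. We have
\[
\sum_jm_j=0,\qquad\sum_jm_jz_j=-\lambda\ne0.
\]
On $H_1=\C\setminus\{z_1,\dots,z_k\}$, the map $q$ is a constant times $\prod_j(z-z_j)^{v_j}$. It is non-constant, so its fibers are finite.

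Its logarithmic derivative $\sum_jv_j/(z-z_j)\in L^\vee\otimes\C$ kills $p(z)$. On $p'(z)$ it takes the value $\sum_jm_j/(z-z_j)$. This rational function has $k$ simple poles and a zero of order exactly two at infinity, so it has $k-2$ zeros in $H_1$. At these zeros $q$ is not an immersion. By (\ref{eq:test}), $k=2$.

The two groups cannot both be singletons $\{a\}$ and $\{b\}$, because a non-zero relation with $K=0$ would then give $a=b$.

In the co-ordinates $x_j=v_j(p)/\lambda$, the set $H_1$ is the line $x_1+x_2=1$ in $(\C^*)^2$. Up to a constant, $q$ is the restriction of the isogeny $(x_1,x_2)\mapsto x_1^{v_1}x_2^{v_2}$, whose kernel is
\[
G=\{(e^{2\pi i\alpha},e^{2\pi i\beta})\;;\;\alpha v_1+\beta v_2\in L^\vee\}.
\]
Suppose that $(\zeta_1,\zeta_2)\in G$ and that $1,\zeta_1,\zeta_2$ are distinct. Then both
\[
(x_1,x_2)=\Bigl(\frac{1-\zeta_2}{\zeta_1-\zeta_2},\frac{\zeta_1-1}{\zeta_1-\zeta_2}\Bigr)
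\quad\text{and}\quad(\zeta_1x_1,\zeta_2x_2)
\]
lie on $H_1$, contrary to (\ref{eq:test}).

So $G$ is covered by the subgroups $\{\zeta_1=1\}$, $\{\zeta_2=1\}$ and $\{\zeta_1=\zeta_2\}$, which meet pairwise trivially. If two of them contain non-trivial elements of $G$, the product of these elements lies in the third, and so each of the two elements determines the other. Hence either $G$ lies in one of the three subgroups, or $G=\{\pm1\}^2$. By symmetry there are three cases.

\emph{Case $G\subset\{\zeta_1=\zeta_2\}$.} Both $v_j$ are primitive, so both groups are singletons. This was excluded above.

\emph{Case $G\subset\{\zeta_2=1\}$.} Put $d=|G|$. Then $v_1/d,v_2$ is a basis of $L^\vee$. The second group is therefore a singleton $\{e\}$, and the first group $F$ has at least two elements. The dual basis of $L$ has the form
\[
\sum_{a\in F}w_aa+d\sum_{b\in C}\mu_bb=0,\qquad e+\sum_{b\in C}\mu_bb=0,
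\]
with positive integers $w_a,\mu_b$ and $\sum_{a\in F}w_a=d$. As $e\ne0$, the set $C$ is non-empty. The first relation generates all relations on $S=F\cup C$, and $e=e_F$. So $B$ is a tower.

\emph{Case $G=\{\pm1\}^2$.} The vectors $u_j=v_j/2$ form a basis of $L^\vee$. The $j$-th group consists either of two copies of $u_j$ or of the single vector $2u_j$. If a group is a singleton $\{e\}$, then $e$ has an even coefficient in every relation. In that case $B\setminus\{e\}$ is balanced and generates a proper sublattice of finite index, contrary to Lemma \ref{lem:lifting} (ii). So the relations are as in (\ref{eq:square}). Finally $C\ne\emptyset$, because $x+x^{-1}+y+y^{-1}$ has a collision at $(1,-1)$ and $(-1,1)$.
\end{proof}

The next lemma is proved in Appendix \ref{subsec:corank3}.

\begin{lemma}\label{lem:corank3}
Let $B$ be balanced of corank three. If all its balanced subsets of corank two are square pyramids, then $B$ has a collision.
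\end{lemma}

\subsubsection{Proof of Theorem \ref{thm:classification}}
The vertex set $S$ of $P$ is balanced. By Lemma \ref{lem:lifting}, it generates $M$, and no balanced subset of $A$ has a collision.

Suppose that $P$ is not a simplex, so that $S$ has corank at least two. A tower with $s=1$ has an element which is a convex combination of the others, so it cannot be a subset of $S$. By Lemma \ref{lem:corank2}, every balanced subset of $S$ of corank two is a square pyramid. By Lemma \ref{lem:corank3}, $S$ has no balanced subset of corank three. Hence $S$ itself has corank two and is a square pyramid.

Suppose that $P$ is a simplex. For $e\in A\setminus S$, the set $S\cup\{e\}$ is balanced of corank two, and it is not a square pyramid. By Lemma \ref{lem:corank2}, $e=e_F$ for some $F\subsetneq S$ with $|F|\ge2$ and $w_F\mid w_a$ for all $a\notin F$. If two such subsets $F,F'$ were incomparable, then $a\in F'\setminus F$ and $b\in F\setminus F'$ would give
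\[
w_F\le w_a<w_{F'}\le w_b<w_F .
\]
So these subsets form a chain, and $A$ is a tower. \qed

\section{Calabi-Yau threefolds}

For reflexive polytopes of dimension four, the towers left open by Theorem \ref{thm:main} can all be decided.

\subsection{Batyrev families}
Let $P$ be a four-dimensional reflexive polytope and let $A=(P\cap M)\setminus\{0\}$. The hypersurfaces $Z_{c,t}$ compactify to Calabi-Yau threefolds $X$ \cite{Batyrev94}. The \emph{polynomial part} of $H^3(X)$ is its image $W_3H^3(Z_{c,t})$.

By \cite{Batyrev93,Batyrev94}, this image has Hodge numbers $(1,m,m,1)$, where $m+4$ is the number of lattice points on the faces of $P$ of dimension at most two. Moreover, its subspace $F^2$ is spanned by $\Omega$ and its first derivatives in $(c,t)$. These classes lie in $V^*\otimes\C$ by Lemma \ref{lem:span}, so the polynomial part equals $V^*$.

In this section $A$ need not generate $M$. However, the deck group of $T\to T_A$ fixes $\Omega$ and its derivatives, so it acts trivially on $V$. We may therefore replace $M$ by $\Z A$ without changing the local system $V$.

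\begin{theorem}\label{thm:CY}
The monodromy group on $V$ is arithmetic if $m\ge2$. It is thin exactly when $P$ is the fan polytope of $\Proj^4$, of $\Proj^4/(\Z/5\Z)$ or of $\Proj(1,1,1,1,4)$.
\end{theorem}

Here $\Z/5\Z$ acts with weights $(0,1,2,3,4)$.

\subsection{Families with several parameters}
Let $m\ge2$. By Theorem \ref{thm:main} we may assume that $A$ is a tower. Then $F_1$ spans an edge or a triangle, whose only lattice points are its vertices and $e=e_{F_1}$. So $e$ is the barycenter, and the weights on $F_1$ are equal. By (\ref{eq:tower}) their common value divides all weights, so it is $1$.

If $F_1$ is an edge, the least weight is attained exactly twice, and Theorem \ref{thm:main} gives arithmeticity. Otherwise the weights are $(1,1,1,3\mu_1,3\mu_2)$.

\subsubsection{The case $(\mu_1,\mu_2)\ne(1,1)$}
Let $\cX$ be the quotient of $(\C^3\setminus0)^2$ by $(\C^*)^2$ acting with weights
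\[
(1,0),\ (1,0),\ (1,0);\qquad(0,1),\ (3\mu_1,\mu_1),\ (3\mu_2,\mu_2).
\]
Its ray vectors are $S\cup\{e\}$, and $-K_\cX$ is a positive multiple of the nef class $(3,1)$. So $\cX$ is adapted to $A$. It is a $\Proj(1,\mu_1,\mu_2)$-bundle $\pi\colon\cX\to\Proj^2$.

Let $\cL$ be the line bundle of weight $(0,1)$, and let $j\le1$ be the number of $\mu_i$ equal to $1$. Then
\[
R\pi_*\cL=\cO\oplus\cO(-3)^{\oplus j},\qquad R\pi_*\cL^{-1}=0.
\]
Thus $\chi(\cL)-\chi(\cL^{-1})=1+j$, and Corollary \ref{cor:linebundle} applies.

\subsubsection{The case $(\mu_1,\mu_2)=(1,1)$}
In suitable co-ordinates, the family contains
\[
W=y+z+\frac{c+f(x)}{yz},\qquad f(x)=x_1+x_2+\frac1{x_1x_2}.
\]
The hypersurface $Z=\{W=t\}$ is open in
\[
Z'=\{yz(y+z-t)+c+f(x)=0\}\subset\C^2\times(\C^*)^2 .
\]
For generic $(c,t)$, the map $H_3(Z)\to H_3(Z')$ is a map of local systems which preserves intersection numbers. In particular, its kernel lies in the radical.

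At $(c,t)=(-3,0)$, the threefold $Z'$ has a $D_4$ singularity at $y=z=0$, $x=(1,1)$. For small $t\ne0$, the function $yz(y+z-t)$ has three critical points with value $0$, and a fourth at $y=z=t/3$. Let $\epsilon_1,\epsilon_2,\epsilon_3$ and $\delta$ be the corresponding cycles in the Milnor fiber. They form the $D_4$ diagram: $\pair{\epsilon_i}{\epsilon_j}=0$ and, with suitable orientations, $\pair\delta{\epsilon_i}=1$.

The fourth critical point lies in $T$, so $\delta$ is the image of a vanishing cycle $\delta_0$ of $Z$. Let $\delta_k$ be the translate of $\delta_0$ as $c$ turns $k$ times around $-3$. By the Picard-Lefschetz formula, $\delta_k$ maps to $\delta\pm k(\epsilon_1+\epsilon_2+\epsilon_3)$ in $H_3(Z')$, with a sign independent of $k$. Therefore, with $\epsilon=\delta_1-\delta_0$, we have $\delta_k=\delta_0+k\epsilon$ in $V$ and $|\pair{\delta_0}\epsilon|=3$. Lemma \ref{lem:criterion} (iii) applies.

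\subsection{Families with one parameter}
If $m=1$, then $P$ is a simplex whose two-dimensional faces contain no lattice points other than vertices. Batyrev's formula gives $h^{2,1}(X)=1$. The classification \cite{KS} has five such polytopes, namely the fan polytopes of
\[
\Proj^4,\quad\Proj^4/(\Z/5\Z),\quad\Proj(1,1,1,1,4),\quad\Proj(1,1,1,1,2),\quad\Proj(1,1,1,2,5).
\]
The subfamily supported on the vertices is hypergeometric. It is the mirror family of the quintic in the first two cases, and of the octic, the sextic and the hypersurface of degree ten in the others. Its monodromy is thin in the first three cases \cite{BT} and arithmetic in the last two \cite{Singh,SV}.

In the last two cases the full group, which is larger, is arithmetic as well. In the first two cases there are no further monomials.

For the octic there is one further monomial. After a finite covering and a rescaling of the variables, the full family is
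\[
y+\frac{c+f(x)}y=t,\qquad f(x)=x_1+x_2+x_3+\frac1{x_1x_2x_3}.
\]
This hypersurface is open in $\{(y-t/2)^2+f(x)=t^2/4-c\}\subset\C\times(\C^*)^3$. Hence $V$ is a subquotient of a local system pulled back from a punctured line by $(c,t)\mapsto t^2/4-c$. The subfamily $c=0$ dominates this line, so its monodromy group has finite index in the full one. The full group is therefore thin. This completes the proof of Theorem \ref{thm:CY}. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:lifting}}\label{subsec:lifting}
In case (ii), the conifold point of $\sum_{a\in B'}x^a$ has at least two preimages under the covering $T_B\to T_{B'}$. They give a collision.

In case (i), write $\Z B=M_1\oplus M_2$, where $M_1$ is the saturation of $\Z B'$. Let $T_B=T_1\times T_2$ be the corresponding decomposition. Pull the given function $W'$ back to $T_1$, and choose a lift $p_j$ of each of the one or two critical points involved. If $M_2=0$ we are done.

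Otherwise let $g=\sum_{a\in B\setminus M_1}c_ax^a$. The projections to $M_2$ of its exponents have $0$ in the interior of their convex hull. So for suitable $c$ the restriction $g(p_j,\cdot)$ has a conifold point. The set of $c$ for which this restriction has a non-degenerate critical point is constructible and has non-empty interior. Hence we may fix $c$ so that such a point $y_j$ exists for each $j$.

By the Morse lemma with parameters, near $(p_j,y_j)$ the function $g$ is the sum of a function $g_j$ of $x\in T_1$ and a non-degenerate quadratic form in new fiber co-ordinates. It suffices to find a collision for the germs $W''+\varepsilon g_j$, with $W''$ supported on $B'$ and $\varepsilon\ne0$.

Suppose that $p_1,p_2$ are non-degenerate with the same value. They have different images in $T_{B'}$, so $p_1^a\ne p_2^a$ for some $a\in B'$. By (\ref{eq:du}), the difference of the two critical values has non-zero derivative in the coefficient of $x^a$. By the implicit function theorem, we can keep this difference equal to zero for small $\varepsilon$.

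Suppose that $p_1$ is isolated and degenerate. Choose $f_1,f_2$ supported on $B'$ such that $f_1$ has a non-degenerate critical point at $p_1$ and $d(g_1+f_2)(p_1)=0$. This is possible because $B'$ is balanced and spans $M_1\otimes\Q$. The function
\[
W'+\sigma f_1+\varepsilon(g_1+f_2)
\]
is critical at $p_1$. Its Hessian determinant there is a polynomial in $\sigma$ with non-zero leading coefficient independent of $\varepsilon$, and it vanishes at $\sigma=\varepsilon=0$. So for small $\varepsilon$ it has a small root $\sigma$. The resulting degenerate critical point is isolated, because the function is a small perturbation of $W'$. \qed

\subsection{Proof of Lemma \ref{lem:corank3}}\label{subsec:corank3}
We use the notation of Section \ref{subsubsec:param}. By (\ref{eq:square}), the primitive generators of adjacent extremal rays of the cone of non-negative relations have the same value of $K$. So all these generators are the vertices of a polygon $\Pi=\{p\ge0,\ K(p)=\kappa\}$.

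Regard the co-ordinates $p_a$ as affine functions on $\Pi$. On each edge, parametrized by $\theta\in[0,1]$, four of them are $\theta,\theta,1-\theta,1-\theta$, and the rest are constant. In particular, a co-ordinate is constant on every edge on which it has no zero.

Let $n_E\ge1$ be the number of co-ordinates vanishing on an edge $E$. Let $n_v$ be the number which vanish on $\Pi$ only at a vertex $v$. If $v\in E$, then restricting to the other edge through $v$ gives $n_E+n_v=2$. So either all $n_E=2$ and all $n_v=0$, or all $n_E=n_v=1$.

A co-ordinate vanishing on $E$ is constant on each edge disjoint from $E$, so those edges are parallel to $E$. Hence $\Pi$ is a triangle or a parallelogram. On a parallelogram, a co-ordinate vanishing only at a vertex would be constant on two adjacent edges, which is impossible. Co-ordinates with no zero on $\Pi$ are constant. This leaves three possibilities for the non-constant co-ordinates, and in each we verify (\ref{eq:test}).

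(a) \emph{They are $x_1,x_1,x_2,x_2,x_3,x_3$, with $x_1+x_2+x_3=1$.} Knowing $q$ on $H_\kappa$ is equivalent to knowing $(x_1^2,x_2^2,x_3^2)$. The fibers are finite, and $(1,1,-1)$ and $(1,-1,1)$ lie in the same fiber.

(b) \emph{They are $x$, $1-x$, $y$, $1-y$, each occurring twice.} Knowing $q$ is equivalent to knowing the squares of $xy$, $(1-x)/x$ and $(1-y)/y$. The fibers are finite, and $(1/3,-1)$ and $(-1,1/3)$ lie in the same fiber.

(c) \emph{They are $x_j$ and $1-x_j$ for $j=1,2,3$, with $x_1+x_2+x_3=1$.} The vertices of $\Pi$ form a basis of $L\otimes\Q$. Up to constants, the values of $q$ on them are
\[
q_j=x_j\prod_{i\ne j}(1-x_i).
\]
These determine the numbers $r_j=x_j/(1-x_j)$ up to a common factor $\lambda$. The equation $\sum_j\lambda r_j/(1+\lambda r_j)=1$ has finitely many solutions $\lambda$, so the fibers are finite.

At $x=(2/3,2/3,-1/3)$, the non-zero vector $\dot x_j=x_j(1-x_j)$ is tangent to $H_\kappa$. The derivative of $\log q_j$ along it is $1-x_1-x_2-x_3=0$. So $q|_{H_\kappa}$ is not an immersion. \qed

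\end{document}
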